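\documentclass[11pt,a4paper]{article}

\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem*{xmp}{Example}
\newtheorem*{xmps}{Examples}
\newtheorem*{rmk}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}

\title{Algebraic multiplication theorems and differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

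\begin{center}
\textbf{Abstract}
\end{center}

We study the series that satisfy both an algebraic differential equation and an algebraic $q$-difference equation, with no restriction on the order or on the degree of either. When $|q|\neq 1$, we show that such a series extends to a finitely valued function on the whole plane. As a first consequence, Ritt's classification of differentially algebraic Poincar\'e functions extends from rational maps to algebraic correspondences. As a second one, the series is algebraic as soon as $q$ is transcendental, and this fails for every algebraic $q$.

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

A multiplication theorem for a function $y$ is an algebraic relation between $y(x)$ and $y(qx)$ or, more generally, a non trivial polynomial equation
\begin{equation} \label{main}
P(x, y(x), y(qx), \ldots, y(q^nx)) = 0.
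\end{equation}
The exponential and the elliptic functions have a multiplication theorem. They are also \emph{differentially algebraic}, which means that they satisfy an algebraic differential equation. It is an old problem to understand which functions have both properties.

Two situations are well understood. In \cite{Poi}, Henri Poincar\'e built meromorphic solutions of $y(qx) = R(y(x))$ for a rational function $R$ and $|q|>1$. Joseph Ritt proved in \cite{Rit} that the differentially algebraic ones all come from rational, exponential or elliptic functions (see also \cite{BB} and \cite{Cas}). In \cite{DVF}, Lucia Di Vizio and Gwladys Fernandes give a Galois theoretic proof and take up the case of an \emph{algebraic} function $R$, for which they obtain a partial result. The other situation is that of a linear equation \eqref{main}. Jean-Pierre Ramis showed in \cite{Ram} that a power series solution is rational if it also satisfies a linear differential equation. Boris Adamczewski, Thomas Dreyfus and Charlotte Hardouin, using the theory of \cite{HS}, extended this in \cite{ADH} to any algebraic differential equation. There are also results on special nonlinear families, such as those of Seiji Nishioka on Riccati equations \cite{Nis}. We know of no such result for the general equation \eqref{main}.

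The difficulty is that \eqref{main} does not express any of its terms rationally from the other ones. If one uses the equation to continue a solution, new branch points may appear at each step, and one has to expect a function with infinitely many branches. We show that a differential equation prevents this. The two equations provide a field $F$ of finite transcendence degree with a derivation and an automorphism. We then look at all the automorphisms of $F$ that arise as the local monodromy of the general solution of the differential equation around a movable branch point. Our main tool, theorem \ref{ramif}, says that the group that they generate has finite orbits. Its invariants turn out to be single valued, and both Nevanlinna theory and Borel's rationality criterion may be applied to them. Theorems \ref{contin}, \ref{ritt}, \ref{transc} and \ref{integer} give the following:

\begin{thm*}
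Let $y$ be a differentially algebraic Puiseux series with complex coefficients that satisfies an equation \eqref{main} for some $q \in \C^\times$.
\begin{enumerate}
\item If $|q| \neq 1$, then $y$ is algebraic over the field of meromorphic functions on $\C$.
\item If $|q| \neq 1$ and the equation has the form $P(y(x),y(qx))=0$, then $y$ is an algebraic function of $x$, of $\exp(ax^r)$ or of $\wp(x^r)$. Here $a \in \C^\times$, $r$ is a positive rational number and $\wp$ is the Weierstrass function of some lattice.
\item If $q$ is transcendental, or if $|q|\neq 1$ and $y \in \Z[[x]]$, then $y$ is algebraic over $\C(x)$.
\end{enumerate}
\end{thm*}

The second assertion is Ritt's theorem for an arbitrary algebraic function $R$. The third one determines the multipliers for which the theorem of \cite{ADH} has a fully nonlinear version: they are exactly the transcendental ones, because $\exp(x)$ satisfies an equation \eqref{main} for any algebraic $q$. Modular functions show that the first two assertions fail for some $q$ of modulus one. The first assertion has an analog for Mahler equations, which we prove at the same time. Note that we do \emph{not} classify the transcendental solutions of a general equation \eqref{main} when $q$ is algebraic.

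We denote by $\cP := \bigcup_m \C((x^{1/m}))$ the field of Puiseux series, which is algebraically closed, and by $\delta$ its derivation $x\,\dd/\dd x$. The letter $\sigma$ stands for one of the following automorphisms of $\cP$:
\begin{itemize}
\item[(Q)] $\sigma(x^r) = q^rx^r$, where $q \in \C^\times$ is not a root of unity and $r \mapsto q^r$ is a fixed homomorphism $\Q \to \C^\times$ that sends $1$ to $q$;
\item[(M)] $\sigma(x^r) = x^{pr}$, where $p \geq 2$ is an integer.
\end{itemize}
In both cases, $\delta\sigma = \lambda\sigma\delta$ for some constant $\lambda \neq 0$. We may always take $x^{1/m}$ as a new variable: this multiplies $\delta$ by $m$ and replaces $q$ with $q^{1/m}$.

A \emph{differential function field} is a finitely generated extension $K$ of $\C$ endowed with a nonzero $\C$-derivation, again written $\delta$. A \emph{model} of $K$ is a smooth finitely generated $\C$-algebra, stable under $\delta$, whose fraction field is $K$. By localizing any affine chart, one gets a model that contains finitely many prescribed elements. All valuations of $K$ are trivial on $\C$.

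\section{Formal solutions}

In this section, $\sigma$ is of type (Q) or (M).

\begin{dfn}
A series $y \in \cP$ is \emph{$\delta$-algebraic} (resp. \emph{$\sigma$-algebraic}) if the $\delta^iy$ (resp. the $\sigma^iy$) for $i \geq 0$ are algebraically dependent over $\C(x)$. It is \emph{$(\delta,\sigma)$-algebraic} if it is both.
\end{dfn}

\begin{prop} \label{hull}
Let $y$ be $(\delta,\sigma)$-algebraic and $F$ the smallest algebraically closed subfield of $\cP$ that contains $\C(x,y)$ and is stable under $\delta$ and $\sigma$. Then $F$ is the algebraic closure of a differential function field, $\sigma(F)=F$, and all the elements of $F$ are $(\delta,\sigma)$-algebraic.
\end{prop}

\begin{proof}
Choose $n$ such that $\sigma^ny$ is algebraic over $\C(x,y,\ldots,\sigma^{n-1}y)$. Each $\sigma^iy$ is $\delta$-algebraic, so that the differential field $K$ generated by $x,y,\ldots,\sigma^{n-1}y$ is finitely generated as a field over $\C$. Its algebraic closure is stable under $\delta$ and contains $\sigma^ny$. It therefore contains $\sigma(K)$ and is equal to $F$. The other assertions hold because the transcendence degree of $F$ is finite.
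\end{proof}

We call $F$ the \emph{hull} of $y$.

\begin{prop} \label{conv}
A $(\delta,\sigma)$-algebraic series is convergent.
\end{prop}

\begin{proof}
Let $F$ be its hull. The finite dimensional space $M := \cP \otimes_F \Omega_{F/\C(x)}$ is a differential module for $\delta(\dd f) := \dd(\delta f)$. The formula $\sigma(\dd f) := \dd(\sigma f)$ defines a semilinear bijection of $M$ with $\delta\sigma = \lambda\sigma\delta$. Consider the set of polar parts of those $a \in \cP$ for which $\delta m = am$ has a nonzero solution $m\in M$. By the formal classification of differential modules (chapter 3 of \cite{PS}), this set is finite, and $M$ is regular singular if it has no nonzero element. Now, the set is stable under $a \mapsto \lambda\sigma(a)$, and a nonzero polar part has an infinite orbit. Hence $M$ is regular singular. By Fuchs' criterion, the monic minimal operator in $\cP[\delta]$ of any element of $M$ has coefficients of order $\geq 0$.

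After changing the variable and multiplying by a power of $x$, we may assume that our series $f$ lies in $x\C[[x]]$. Let $P \in \C[x,Y_0,\ldots,Y_r]$ be irreducible with $P(x,f,\ldots,\delta^rf)=0$ and $r$ minimal, and denote by $b_j$ the value of $\partial P/\partial Y_j$ at $(x,f,\ldots,\delta^r f)$. Then $b_r \neq 0$, the forms $\dd f, \ldots, \dd\delta^{r-1}f$ are independent, and $\sum b_j\delta^j(\dd f)=0$. It follows that $\ord b_j \geq \ord b_r$ for all $j$. Malgrange's theorem (\cite{Mal}, see also theorem 1 of \cite{GG}) says that a formal solution with this property converges.
\end{proof}

The next lemma goes back to Hurwitz \cite{Hur}.

\begin{lem} \label{rec}
Let $T$ be either $\delta$ or an automorphism of type \textup{(Q)}, and $f = \sum f_nx^n \in \C[[x]]$ a $T$-algebraic series. For all large $\ell$, the series $z := x^{-\ell}\sum_{n>\ell}f_nx^n$ satisfies an equation
\[
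A(T)z = x\,\Phi(x,z,Tz,\ldots,T^rz),
\]
where $A \neq 0$ and $\Phi$ are polynomials with complex coefficients.
\end{lem}

\begin{proof}
Choose an equation $P[f] := P(x,f,\ldots,T^rf) = 0$ of minimal degree in $Y_0,\ldots,Y_r$. The series $(\partial P/\partial Y_j)[f]$ are not all zero. Let $\ell_0$ be the least of their orders and $\alpha_j$ their coefficients of $x^{\ell_0}$. Take $\ell>\ell_0$ and write $f = u + x^\ell z$. We have $T(x^\ell z) = x^\ell T_\ell z$ with $T_\ell = \delta+\ell$ or $T_\ell = q^\ell\sigma$. Taylor's formula gives
\[
0 = P[u] + x^{\ell+\ell_0}\sum_j \alpha_jT_\ell^jz + x^{\ell+\ell_0+1}\Phi_0(x,z,\ldots,T^rz)
\]
for some polynomial $\Phi_0$. Since $z(0)=0$, the polynomial $P[u]$ is a multiple of $x^{\ell+\ell_0+1}$, and it only remains to divide by $x^{\ell+\ell_0}$.
\end{proof}

\section{Transversal valuations}

We let $K$ be a differential function field of transcendence degree $n+1$. A valuation of $K$ is \emph{divisorial} if it is discrete and its residue field has transcendence degree $n$. In this section, proportional valuations are identified.

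\begin{dfn}
A divisorial valuation $v$ of $K$ is \emph{transversal} if there exists $a \in K^\times$ such that $a\delta$ preserves the valuation ring $\cO_v$ but not its maximal ideal.
\end{dfn}

\begin{lem} \label{box}
\begin{enumerate}
\item Let $v$ be transversal, with value group $\Z$, residue field $\kappa$ and completion $\widehat K$. If $t \in \widehat K^\times$ and $e := v(t)>0$, then $\delta t \neq 0$ and there is an embedding of valued fields $\widehat K \subset \overline\kappa((t^{1/e}))$, inducing $\kappa \subset \overline \kappa$, for which $\delta = \delta(t)\,\dd/\dd t$.
\item A valuation of a finite extension of $K$ is transversal if and only if its restriction to $K$ is.
\end{enumerate}
\end{lem}

\begin{proof}
If $\pi \in K$ is a uniformizer, then $a\delta(\pi)$ is a unit, so that $D := \delta/\delta(\pi)$ preserves $\cO_v$. The map $f \mapsto \sum_j (-\pi)^jD^j(f)/j!$ is a ring endomorphism of $\widehat\cO_v$. It kills $\pi$, is the identity modulo $\pi$, and takes its values in the kernel of $D$. Thus $\widehat K = \kappa((\pi))$ with $D = \dd/\dd\pi$. Over $\overline\kappa$, we may use an $e$-th root of $t$ as a new uniformizer, and this proves the first assertion.

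Let $v'$ extend $v$ to a finite extension, with uniformizer $\pi'$. Clearly, $v$ is divisorial if and only if $v'$ is. If $v$ is transversal, the completion at $v'$ lies in $\overline\kappa((\pi'))$ with $\delta/\delta(\pi') = \dd/\dd\pi'$, and $v'$ is transversal. Conversely, if $v'$ is transversal, the first assertion shows that $\pi\delta/\delta(\pi)$ sends $\cO_{v'}$ into its maximal ideal. It then sends $\cO_v$ into $\pi\cO_v$, and $v$ is transversal.
\end{proof}

We now fix $t \in K$ with $\delta t \neq 0$, and we set $\theta := t\delta/\delta(t)$, so that $\theta t = t$. This derivation acts on $\Omega := \Omega_{K/\C(t)}$ by $\theta(a\,\dd f) = \theta(a)\dd f + a\,\dd\theta f$. If $C$ is an algebraically closed extension of $\C$, we write $\cP_C$ for the field of Puiseux series in $t$ over $C$, endowed with $\theta = t\,\dd/\dd t$. The $\C$-derivations of $C$ act on $\cP_C$ through the coefficients and commute with $\theta$.

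\begin{dfn}
An \emph{expansion} of $K$ is a $\C(t)$-embedding $\phi : K \to \cP_C$ that commutes with $\theta$. It is \emph{complete} if the maps $\dd f \mapsto D\phi(f)$, for $D \in \mathrm{Der}_\C(C)$, span the $\cP_C$-vector space $\mathrm{Hom}_K(\Omega,\cP_C)$.
\end{dfn}

\begin{xmp}
A transversal valuation $v$ with $v(t)>0$ gives an expansion over $C = \overline\kappa$ by lemma \ref{box}. It is complete. Indeed, if $g_1,\ldots,g_n \in \cO_v$ lift a transcendence basis of $\kappa$, and $D_1,\ldots,D_n$ are the dual derivations of $C$, then the matrix $(D_k\phi(g_l))$ reduces to the identity.
\end{xmp}

The idea of the next lemma is that differentiating $t^m$ with respect to a variable exponent $m$ would produce a logarithm, whereas in a complete expansion the variational equation has none.

\begin{lem} \label{orders}
If $f \in K^\times$, then $\ord\phi(f)$ takes only finitely many values when $\phi$ runs through the complete expansions of $K$.
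\end{lem}

\begin{proof}
Assume that there are complete expansions $\phi_1,\phi_2,\ldots$, with valuations $v_i := \ord\circ\,\phi_i$, such that the $m_i := v_i(f)$ are all distinct. Then $f$ is transcendental over $\C(t)$ and $\omega := \dd f/f \in \Omega$ is not zero. Let $\sum_{j=0}^r a_j\theta^j$, with $a_r=1$, be its minimal operator over $K$. We first show that, for each $i$,
\begin{equation} \label{simple}
v_i(a_j) \geq 0 \ \text{ for all } j \quad \text{and} \quad \min(v_i(a_0),v_i(a_1))=0.
\end{equation}
The series $D\phi_i(f)/\phi_i(f)$ are killed by this operator. Since $\omega,\ldots,\theta^{r-1}\omega$ are independent and $\phi_i$ is complete, $r$ of them have a nonzero Wronskian. Taking linear combinations, we get solutions $u_1,\ldots,u_r$ with distinct orders $\rho_1,\ldots,\rho_r$. The quotient $\theta^ju_k/u_k$ reduces to $\rho_k^j$. By Vandermonde, the $a_j$ are integral and $\sum a_jX^j$ reduces to $\prod(X-\rho_k)$. This polynomial does not have a double root at $0$, and \eqref{simple} follows.

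Put $\mu := \theta f/f$ and $h_j := \theta^{j-1}\mu$ for $2 \leq j \leq r$. We have $v_i(\mu-m_i)>0$ and $v_i(h_j)>0$. Since $\theta\omega = \dd\mu$, there exists $b \in K$ such that, in $\Omega_{K/\C}$,
\begin{equation} \label{rel}
a_0\frac{\dd f}f + a_1\dd\mu + \sum_{j \geq 2}a_j\dd h_j = b\frac{\dd t}t.
\end{equation}
By Hironaka's theorem, there is a smooth projective variety $Y$ with function field $K$ on which $t,f,\mu,a_j,h_j$ are morphisms to $\mathbb P^1$, and on which the divisors of $t$, of $f$ and of the nonzero $h_j$ are supported on a simple normal crossing divisor $E$. Let $\eta_i \in Y$ be the center of $v_i$. Let $Z$ be minimal among the closed subsets that contain $\eta_i$ for infinitely many $i$, and discard the other indices. Then $Z$ is irreducible, and any neighborhood of its generic point $\eta$ contains all but finitely many $\eta_i$.

Let $(\cO,\mathfrak m)$ be the local ring at $\eta$. From what we know at the points $\eta_i$, we see that $t,h_j \in \mathfrak m$, that $\mu,a_j \in \cO$, that $\mu$ is not constant on $Z$, and that $a_0$ or $a_1$ is a unit. Let $z_1,\ldots,z_k$ be equations of the components of $E$ through $\eta$. Up to units, we have $f = z^\alpha$ and $t = z^\beta$ with $\alpha,\beta \in \Z^k$ and $\beta \neq 0$. These two vectors are independent, since $\alpha = m\beta$ would give $m_i=m$ for all large $i$.

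Let $\Lambda$ be the stalk of $\Omega^1_Y(\log E)$ at $\eta$. Since $\mu$ is not constant on $Z$, the forms $\dd\mu$ and $\dd z_l/z_l$ are part of a basis of $\Lambda$. The residues of $\dd f/f$, $\dd t/t$ and $\dd\mu$ are $\alpha$, $\beta$ and $0$. These three forms are therefore independent in $\Lambda/\mathfrak m\Lambda$. On the other hand, $\dd h_j \in h_j\Lambda \subset \mathfrak m\Lambda$. Equation \eqref{rel} now shows first that $b \in \cO$, and then that $a_0,a_1 \in \mathfrak m$. This is a contradiction.
\end{proof}

We fix a non principal ultrafilter on the positive integers, and ``almost all'' will refer to it. If $(\phi_i)$ is a sequence of complete expansions and $f \in K$, lemma \ref{orders} shows that $\ord\phi_i(f)$ has the same value $w(f) \in \Q\cup\{\infty\}$ for almost all $i$. The following is a Newton polygon argument in the style of \cite{GS}.

\begin{lem} \label{support}
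Let $(\phi_i)$ be a sequence of complete expansions, $f \in K$ and $B \in \mathbb R$. Then the finite set of exponents $\leq B$ that occur in $\phi_i(f)$ is the same for almost all $i$.
\end{lem}

\begin{proof}
Put $f_0 := f$ and, as long as $f_j \neq 0$, put $r_j := w(f_j)$ and $f_{j+1} := (\theta-r_j)f_j$. For each $j$, the numbers $r_0<\cdots<r_j$ are the first exponents of $\phi_i(f)$ for almost all $i$. We are done if the process stops. Otherwise, it is enough to show that the $r_j$ lie in a finitely generated subgroup of $\Q$, because they then tend to infinity.

Let $P \in \C[t,Y_0,\ldots,Y_n]$ be nonzero with $P[f] := P(t,f,\ldots,\theta^nf)=0$. Write $P_\alpha$ for its partial derivatives with respect to the $Y_l$, and put $b_d := \min_{|\alpha|=d}w(P_\alpha[f])$. We have $b_0=\infty$, and the set of $d$ with $b_d<\infty$ is finite and not empty. Since $(r_j)$ is strictly increasing, there exist $d \geq 1$ and $j_0$ such that
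\[
b_d+dr_j < b_{d'}+d'r_j \quad \text{for all } d' \neq d \text{ and } j \geq j_0.
\]
Choose $\beta$ with $|\beta|=d-1$ such that $w((\partial P_\beta/\partial Y_l)[f]) = b_d$ for some $l$.

Fix $J \geq j_0$ and choose one $\phi_i$ whose order agrees with $w$ on $f_0,\ldots,f_J$ and on all $P_\alpha[f]$. Let $\chi_l$ be the coefficient of $t^{b_d}$ in the expansion of $(\partial P_\beta/\partial Y_l)[f]$, and $\chi(X) := \sum_{l=0}^n\chi_lX^l \neq 0$. For $j_0 \leq j \leq J$, write $\phi_i(f) = s_j + c_jt^{r_j}+\cdots$, where $s_j$ is the sum of the first $j$ terms. In the Taylor expansion of $P_\beta[s_j]$ around $\phi_i(f)$, the terms of degree $k$ have order at least $b_{d-1+k}+kr_j$, and this exceeds $b_d+r_j$ unless $k=1$. Hence
\[
P_\beta[s_j] = -c_j\chi(r_j)t^{b_d+r_j} + \text{terms of higher order}.
\]
If $\chi(r_j) \neq 0$, it follows that $r_j$ belongs to the group generated by $1,b_d,r_0,\ldots,r_{j-1}$. This last property thus fails for at most $n$ indices between $j_0$ and $J$. Since it does not involve $i$ and $J$ is arbitrary, the lemma is proved.
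\end{proof}

\begin{prop} \label{finite}
If $t \in K^\times$, there are only finitely many transversal valuations $v$ of $K$ such that $v(t)>0$.
\end{prop}

\begin{proof}
Assume that $v_1,v_2,\ldots$ are distinct such valuations. Then $\delta t \neq 0$ and we obtain complete expansions $\phi_i$ over fields $C_i$ of transcendence degree $n$. Let $y_1,\ldots,y_n$ be a transcendence basis of $K/\C(t)$. If $D_1,\ldots,D_n$ is a basis of $\mathrm{Der}_\C(C_i)$, then $J_i := \det(D_k\phi_i(y_l))$ is not zero. Moreover, $\theta J_i = \phi_i(h)J_i$, where $h \in K$ is the trace of the matrix of $\theta$ in the basis $(\dd y_l)$.

Adjoin to $K$ an indeterminate $u$ with $\theta u = hu$, and to $C_i$ an indeterminate constant $\gamma$. Sending $u$ to $\gamma J_i$ extends $\phi_i$ to an expansion of $K(u)$ over $\overline{C_i(\gamma)}$, which is complete thanks to $\partial/\partial\gamma$. By lemma \ref{orders}, both $\ord J_i$ and $\ord\phi_i(y_l)$ are bounded. There is therefore a number $B$, independent of $i$, such that the determinant $J_i$ remains nonzero when we delete from each $\phi_i(y_l)$ the terms with exponent $>B$. Thus no nonzero derivation of $C_i$ kills all the remaining coefficients, and $n$ of these coefficients are algebraically independent over $\C$.

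By lemma \ref{support}, the remaining exponents lie in a fixed finite set $S$ for almost all $i$. Let $m$ be a common denominator of $S$. For $r \in S$, the element
\[
g_{l,r} := t^{-mr}\Bigl(\prod_{r' \in S,\ r'<r}(\theta-r')\,y_l\Bigr)^m \in K
\]
is integral at $v_i$. Up to a nonzero rational factor, its residue is the $m$-th power of the coefficient of $t^r$ in $\phi_i(y_l)$. Hence there are $g_1,\ldots,g_n$ among the $g_{l,r}$ whose residues are algebraically independent for almost all $i$. All these $v_i$ induce the $t$-adic valuation on $\C(g_1,\ldots,g_n)(t)$. But $K$ is finite over this field, and a valuation has only finitely many extensions to a finite extension.
\end{proof}

\begin{rmk}
In geometric terms, a foliation by curves has finitely many dicritical divisors. On a surface, this is a consequence of Seidenberg's reduction of singularities \cite{Sei}. The above proof does not require to reduce the singularities of the foliation.
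\end{rmk}

\section{Local monodromy}

We let $F$ be an algebraic closure of a differential function field $K$. We denote by $G$ the group of $\C$-automorphisms $g$ of $F$ such that $g\delta g^{-1} \in \C^\times\delta$. It contains $U := \Gal(F/K)$. If $g \in G$, then $gUg^{-1} = \Gal(F/gK)$ is commensurable with $U$, so that $UgU/U$ is finite.

\begin{dfn}
A valuation $w : F^\times \to \Q$ is \emph{movable} if its restriction to $K$ is transversal and $w(\delta f) = w(f)-1$ for all $f \in F^\times$ with $w(f) \neq 0$. Its \emph{monodromy group} $I_w$ consists of those $g \in G$ that commute with $\delta$, preserve $w$ and act trivially on its residue field.
\end{dfn}

By lemma \ref{box}, these notions depend on $(F,\delta)$ but not on $K$. In particular, $G$ permutes the movable valuations, and the set $\cI := \bigcup_w I_w$ is stable under conjugation by $G$.

If $w$ is movable, then $w(K^\times) = \frac 1e\Z$ for some integer $e \geq 1$, that we call the \emph{index} of $w$ on $K$. In $\widehat K = \kappa((\pi))$, the series $\pi/\delta\pi$ has positive valuation, so that $\dd\pi/\delta\pi$ has a primitive $\tau$ without constant term. We have $\delta\tau=1$ and $w(\tau)=1$. Lemma \ref{box} then gives
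\begin{equation} \label{time}
K \subset \overline\kappa((\tau^{1/e})) \quad \text{with} \quad \delta = \dd/\dd\tau.
\end{equation}
The completion of $F$ is the field of series $\sum c_j\tau^{r_j}$ with $c_j \in \overline\kappa$, $r_j \in \Q$ and $r_j \to \infty$.

\begin{xmp}
Let $A$ be a model of $K$ and $\mathfrak p$ a prime of height one which is not stable under $\delta$. If $\pi$ is a uniformizer at $\mathfrak p$, then $\delta\pi$ is a unit. Any extension to $F$ of the $\mathfrak p$-adic valuation is therefore movable, of index $1$ on $K$.
\end{xmp}

\begin{lem} \label{cosets}
\begin{enumerate}
\item The movable valuations of index $>1$ have only finitely many restrictions to $K$.
\item The set $\cI$ lies in a finite union of cosets $gU$, and each element of $\cI$ has a positive power in $U$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $A$ be a model of $K$ and $w$ a movable valuation. If $w \geq 0$ on $A$, then all the derivatives of any $f \in A$ have non negative order. Only integral exponents can then occur in the expansion \eqref{time} of $f$, and the index is $1$. Otherwise, $w$ is negative on one of finitely many generators of $A$. The first assertion thus follows from proposition \ref{finite}.

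An element $g \in I_w$ extends to the completion of $F$ and still commutes with $\delta$. It fixes the constants $\overline\kappa$, since they map isomorphically onto the residue field. It fixes $\tau$, which is the only solution of $\delta\tau=1$ with positive valuation. It therefore multiplies $\tau^{1/e}$ by an $e$-th root of unity, and $g \in U$ when this root is $1$. Hence $I_w \cap U$ has finite index in $I_w$, and $I_w \subset U$ when $e=1$. Valuations with the same restriction to $K$ are conjugate under $U$. By the first assertion, $\cI$ is thus contained in finitely many double cosets $UgU$.
\end{proof}

\begin{dfn}
The \emph{uniform part} of $F$ is the field $F_0$ of the elements that are fixed by $\cI$.
\end{dfn}

It is stable under $\delta$ and under $G$. The proof of the next theorem uses the classical argument of Dietzmann (see 14.5.7 of \cite{Rob}, and \cite{Usa} for topological groups).

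\begin{thm}[Ramification] \label{ramif}
The field $F$ is algebraic over $F_0$. Moreover, if $c \in F_0$ and $A$ is a model of $K$, then $K(c)/K$ is unramified above any height one prime of $A$ which is not stable under $\delta$.
\end{thm}

\begin{proof}
By lemma \ref{cosets}, there exist $\iota_1,\ldots,\iota_s \in \cI$ and $e \geq 1$ with $\cI \subset \bigcup_j\iota_jU$ and $\iota_j^e \in U$ for all $j$. Let $N$ be the group generated by $\cI$. Given $g \in N$, write
\[
gU = h_1\cdots h_\ell U \quad \text{with } h_i \in \cI \text{ and } \ell \text{ minimal}.
\]
If $h_1 = \iota_ju$ with $u \in U$, then $gU = \iota_j(uh_2u^{-1})\cdots(uh_\ell u^{-1})U$. Going on from left to right, we may assume that each $h_i$ is one of the $\iota_j$. Suppose that some $\iota_j$ occurs $e$ times. With the rule $\iota_jh = (\iota_jh\iota_j^{-1})\iota_j$, we can move these $e$ factors to the right end, where $U$ absorbs them. This contradicts the minimality of $\ell$. Hence $\ell \leq s(e-1)$ and $NU/U$ is finite. Any element of $K$ thus has a finite orbit under $N$, and is algebraic over $F_0$.

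For the second assertion, let $w$ be an extension to $F$ of the valuation of such a prime. It is movable, and its inertia group in $U$ is contained in $I_w$. This inertia group therefore fixes $c$.
\end{proof}

\begin{rmk}
It is essential for what follows that the same field $F_0$ works for all the choices of $K$ and $A$ inside $F$.
\end{rmk}

\section{Analytic continuation}

We let $F \subset \cP$ be the hull of a $(\delta,\sigma)$-algebraic series and $F_0$ its uniform part. We denote by $\cM \subset \cP$ the field of all series $f(x^{1/m})$, where $m \geq 1$ and $f$ is meromorphic on $\C$ in case (Q), and on the open unit disk in case (M).

\begin{thm}[Continuation] \label{contin}
Assume that $\sigma$ is of type \textup{(M)}, or of type \textup{(Q)} with $|q| \neq 1$. Then $F_0 \subset \cM$. In particular, any $(\delta,\sigma)$-algebraic series is algebraic over $\cM$.
\end{thm}

\begin{proof}
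Fix $c \in F_0$ and $\rho>0$, with $\rho<1$ in case (M). Let $K \subset F$ be a differential function field whose algebraic closure is $F$, and $A$ a model of $K$. By proposition \ref{conv}, all the elements of $A$ converge on a common punctured disk. After replacing $K$ and $A$ with their images under a suitable power of $\sigma$, we may assume that they converge for $0<|x|<\rho$. Setting $x=e^z$, we see them as holomorphic functions on the half plane $H := \{\mathrm{Re}\,z<\log\rho\}$, with $\delta = \dd/\dd z$. This defines a holomorphic map $\gamma$ from $H$ to $V := \mathrm{Spec}\,A$.

Let $A' \subset F$ be the integral closure of $A$ in $K(c)$ and $V' := \mathrm{Spec}\,A'$. Since $V$ is smooth, the branch locus of $V' \to V$ has pure codimension one (Zariski--Nagata). If $\mathfrak p$ is the ideal of one of its components, then $\delta\mathfrak p \subset \mathfrak p$ by theorem \ref{ramif}. If $\gamma(z_0)$ belonged to this component, a nonzero $f \in \mathfrak p$ would vanish at $z_0$ together with all its derivatives, which is absurd. Thus $\gamma(H)$ does not meet the branch locus.

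The elements of $A'$ are convergent, and they define a lifting of $\gamma$ to $V'$ over some smaller half plane. Away from the branch locus, $V' \to V$ is a covering map, and $H$ is simply connected. The lifting therefore extends to $H$. As $c$ is a quotient of two elements of $A'$, it extends to a meromorphic function on $H$. If $c \in \C((x^{1/m}))$, this function has period $2\pi im$, and $c$ is a meromorphic function of $x^{1/m}$ for $|x|<\rho$. Since $\rho$ was arbitrary, we get $c \in \cM$. The last assertion follows from theorem \ref{ramif}.
\end{proof}

Note that $\cM$ is itself algebraic over the field of meromorphic functions of $x$.

\begin{xmps}
\begin{enumerate}
\item The modular invariant $j$, as a series in $x = e^{2\pi iz}$, is $(\delta,\sigma)$-algebraic in case (M) thanks to the modular equations. The unit disk can therefore not be enlarged.
\item Let $y(x) := j\bigl(i\frac{1+x}{1-x}\bigr)$. The transformation $z \mapsto (2z+1)/(2-z)$ has determinant $5$ and acts on $x$ as multiplication by $q = (3+4i)/5$, which is not a root of unity. Thus $y(x)$ and $y(qx)$ satisfy the modular equation of level $5$. Since $y$ is $\delta$-algebraic and has a natural boundary, the assumption $|q| \neq 1$ cannot be removed, either here or in the next section.
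\end{enumerate}
\end{xmps}

\section{Multiplication theorems}

We assume that $\sigma$ is of type (Q) with $|q| \neq 1$. We will use the following facts from Nevanlinna theory \cite{Hay}, in which $c$ is a non constant meromorphic function on $\C$ and $T(r,c)$ is its characteristic. If $f$ is a rational function, then $T(r,f(c)) = \deg(f)T(r,c)+O(1)$. If $T(r,c) = O(\log r)$, then $c$ is rational. If $c$ is transcendental and takes each value $a$ with multiplicity at least $k_a \in \{1,2,\ldots,\infty\}$, apart from finitely many points, then $\sum_a(1-1/k_a) \leq 2$.

As in the theory of Latt\`es maps (see \cite{Mil}), we look for an invariant orbifold. It will be provided by the movable valuations.

\begin{thm}[Multiplication] \label{ritt}
Let $y \in \cP$ be such that $y$ and $\sigma y$ are algebraically dependent over $\C$. Then $y$ is $\delta$-algebraic if and only if it is algebraic over one of the fields
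\[
\C(x), \qquad \C(\exp(ax^r)), \qquad \C(\wp(x^r)),
\]
where $a \in \C^\times$, $r \in \Q_{>0}$ and $\wp$ is the Weierstrass function of a lattice.
\end{thm}

\begin{proof}
The condition is clearly sufficient. Conversely, let $y$ be $\delta$-algebraic and not constant, let $F$ be its hull, and let $L \subset F$ be the algebraic closure of $\C(y)$. We have $\sigma(L)=L$. We may assume that $|q|>1$, and we may change the variable. Write $\cM_1$ for the field of meromorphic functions of $x$ on $\C$, and $M := L \cap \cM_1$. This field is stable under $\sigma$.

\emph{Step 1: meromorphic elements.}
By theorem \ref{contin}, we may assume that $y$ is a convergent Laurent series which is algebraic over $\cM_1$. The roots of its minimal polynomial are obtained from $y$ by continuation along finitely many loops. For large $k$, these loops lie in a disk on which $\sigma^{-k}y$ is meromorphic. The algebraic relation between $y$ and $\sigma^{-k}y$ is then satisfied by all the roots. Hence the coefficients of the minimal polynomial lie in $M$, and $M \neq \C$. Using theorem \ref{contin} and another change of variable, we can choose a differential function field $K \subset \cM_1$ with algebraic closure $F$ such that $K \cap L \neq \C$.

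By Picard's theorem, a function field of one variable contained in $M$ has genus at most one. Assume that one of them has genus one. It is generated by $\wp(g)$ and $\wp'(g)$ for some entire function $g$. Its compositum with its image under $\sigma$ also has genus one, so that the holomorphic forms $\dd g$ and $\dd\sigma g$ are proportional. An eigenvector of $\sigma$ in $\cP$ is a monomial. Hence $g = \alpha x^r+\beta$, and we are done by the addition theorem.

We may therefore assume that all these fields have genus zero, and write
\[
K \cap L = \C(c), \quad \C(c,\sigma c) = \C(u), \quad c = f(u), \quad \sigma c = g(u),
\]
where $c,u \in M$ and $f,g$ are rational functions. We may also assume that $c$ is transcendental over $\C(x)$. Then $\deg f \neq \deg g$: otherwise we would have $T(|q|r,c) = T(r,c)+O(1)$, and hence $T(r,c) = O(\log r)$.

\emph{Step 2: the orbifold.}
For $a \in \mathbb P^1(\C)$, put $\pi_a := c-a$, or $\pi_a := 1/c$ if $a=\infty$, and
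\[
\nu(a) := \inf\{w(\pi_a) : w \text{ movable},\ w(\pi_a)>0\}.
\]
By lemma \ref{cosets}, the indices on $K$ are bounded, so that $\nu(a) \in \Q_{>0}\cup\{\infty\}$. The same lemma shows that $\nu(a) \geq 1$ for all but finitely many $a$. Choose a model $A$ of $K$ with $c \in A$ and $\delta c \in A^\times$. For all but finitely many $a$, there is a height one prime of $A$ containing $c-a$. This prime is not stable under $\delta$ and has $c-a$ as a uniformizer. Thus $\nu(a)=1$ for all but finitely many $a$.

Since $K \cap L = \C(c)$, the group $\Gal(F/K)$ maps onto $\Gal(L/\C(c))$, and is transitive on the places of $L$ above $a$. The infimum $\nu(a)$ is therefore unchanged if we require $w$ to induce a prescribed place of $L$ above $a$. As $\sigma$ permutes the movable valuations, the same statement holds for $\sigma c$, with the same function $\nu$. Now let $b$ be a point of the $u$-line, with local parameter $\pi$, and fix a place of $L$ above $b$. If we compute in both ways the infimum of $w(\pi)$ over the movable $w$ that induce this place, we find
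\begin{equation} \label{orb}
\frac{\deg_bf}{\nu(f(b))} = \frac{\deg_bg}{\nu(g(b))},
\end{equation}
where $\deg_b$ is the local degree. Put $\chi := 2-\sum_a(1-1/\nu(a))$. Subtract $1$ from both sides of \eqref{orb} and sum over $b$. The Riemann--Hurwitz formula gives $\chi\deg f-2 = \chi\deg g-2$, and it follows that $\chi=0$.

\emph{Step 3: the invariant form.}
Since $\chi=0$, the algebraic differential form
\[
\omega := \prod_{a \neq \infty}(c-a)^{1/\nu(a)-1}\,\dd c
\]
has order $1/\nu(a)-1$ at each $a \in \mathbb P^1(\C)$, including $\infty$. By \eqref{orb}, the forms $\omega$ and $\sigma\omega$ have the same order at each point of the $u$-line. They are therefore proportional, and $\omega = \alpha x^{r}\dd x/x$ for some $\alpha \in \C^\times$ and $r \in \Q$. Some power of this identity is an identity between meromorphic differentials on $\C$. Comparing orders, we see that if $c(x_0)=a$ with $x_0 \neq 0$, then the multiplicity of $c$ at $x_0$ is exactly $\nu(a)$. We may thus take $k_a = \nu(a)$ when $\nu(a)$ is an integer, and $k_a=\infty$ otherwise. We get
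\[
\sum_a\Bigl(1-\frac 1{k_a}\Bigr) \leq 2 = \sum_a\Bigl(1-\frac 1{\nu(a)}\Bigr),
\]
which forces each finite $\nu(a)$ to be an integer. The values of $\nu$ that differ from $1$ then form one of the lists
\[
(\infty,\infty),\quad (2,2,\infty),\quad (2,2,2,2),\quad (3,3,3),\quad (2,4,4),\quad (2,3,6).
\]
Classically, $\omega$ is then an invariant form on a ramified cover $E$ of the $c$-line, where $E$ is the multiplicative group in the first two cases and an elliptic curve in the other ones. The function field of $E$ embeds into $L$ over $\C(c)$.

If $E$ is the multiplicative group, we obtain a non constant $\xi \in L$ such that $\delta\xi/\xi$ is a constant multiple of $x^r$. Then $r \geq 0$, and $\xi$ is a constant multiple of a power of $x$ or of some $\exp(ax^r)$. If $E$ is elliptic, then $r>0$ because $\omega$ is holomorphic on $E$, and $L$ contains $\wp(\alpha x^r/r+\beta)$ for some lattice and some $\beta$. In each case, $y$ has the required form.
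\end{proof}

\begin{rmk}
When $y$ is transcendental over $\C(x)$, the number $q^r$ is rational in the exponential case, and rational or imaginary quadratic in the elliptic case. For any other multiplier with $|q| \neq 1$, the Poincar\'e function of an algebraic germ is either algebraic or differentially transcendental.
\end{rmk}

\section{Integrality}

In this section, $\sigma$ is of type (Q). We consider rings $R := \Z[s]$, where $s = (s_1,\ldots,s_d)$ consists of $d \geq 0$ algebraically independent complex numbers, and finite extensions $k \subset \C$ of $\Q(s)$. We write $\overline R$ for the integral closure of $R$ in $k$. The \emph{infinite valuations} of $k$ are the extensions of the valuation $-\deg$ of $\Q(s)$, where $\deg$ is the total degree.

\begin{dfn}
A series $\sum f_nx^n \in k[[x]]$ is \emph{bounded over $R$} if there exist a nonzero $a \in R$ and $C>0$ such that, for all $n$, we have $a^{n+1}f_n \in \overline R$ and $v(f_n) \geq -C(n+1)$ for each infinite valuation $v$.
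\end{dfn}

\begin{lem} \label{gcd}
If $s_1=q$ and $A,B \in R[X]$ are nonzero, then the greatest common divisor of $A(n)$ and $B(q^n)$ in $R$ takes only finitely many values for large $n$.
\end{lem}

\begin{proof}
For large $n$, both are nonzero, and the degree of their gcd $g_n$ is bounded because that of $A(n)$ is. The Mahler measure is multiplicative and at least $1$ on nonzero elements of $R$. The measure of $g_n$ is thus at most that of $B(q^n)$, which is at most the sum of the absolute values of the coefficients of $B \in \Z[s,X]$. There are finitely many integer polynomials of bounded degree and bounded measure.
\end{proof}

\begin{prop} \label{bounded}
If $q$ is transcendental, then any $(\delta,\sigma)$-algebraic $f \in \C[[x]]$ is bounded over some ring $R = \Z[s]$ with $s_1=q$.
\end{prop}

\begin{proof}
It is sufficient to consider the series $z = \sum_{n \geq 1}z_nx^n$ of lemma \ref{rec}, for which we have two equations
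\[
A(\delta)z = x\,\Phi(x,z,\delta z,\ldots) \quad \text{and} \quad B(\sigma)z = x\,\Psi(x,z,\sigma z,\ldots).
\]
They express $A(n)z_n$ and $B(q^n)z_n$ as linear combinations of monomials $z_{n_1}\cdots z_{n_j}$ with $n_1+\cdots+n_j<n$. In particular, there is a finitely generated field $k$ that contains $q$, the coefficients of $f$ and those of both equations. Choose a transcendence basis $s$ of $k$ with $s_1=q$. After clearing denominators, the equations, and hence our linear combinations, have coefficients in $\overline R$. Let $\widetilde A,\widetilde B \in R[X]$ be the norms of $A$ and $B$. They are multiples of $A$ and $B$ in $\overline R[X]$.

By lemma \ref{gcd}, there are $n_0$ and a nonzero $a \in R$ such that $\gcd(\widetilde A(n),\widetilde B(q^n))$ divides $a$ for $n \geq n_0$, and $a^nz_n \in \overline R$ for $n<n_0$. We show by induction that $a^nz_n \in \overline R$ for all $n$. If $n \geq n_0$ and $\zeta := a^{n-1}z_n$, the induction hypothesis shows that $\widetilde A(n)\zeta$ and $\widetilde B(q^n)\zeta$ lie in $\overline R$. Hence $a\zeta$ is integral at each valuation of $k$ above a prime element of the factorial ring $R$, and $a\zeta \in \overline R$.

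An infinite valuation $v$ is trivial on $\Q$, so that $v(A(n))$ is constant for large $n$. The first equation then gives $v(z_n) \geq -Cn$ by induction, provided $C$ is large enough.
\end{proof}

The following is a form of Borel's rationality criterion over a finitely generated field. Criteria of this kind have already been applied to linear $q$-difference equations, for instance in \cite{DV}.

\begin{prop} \label{borel}
Let $f \in k[[x]]$ be bounded over $R$. Assume that, for each $\xi \in [2,3]^d$ with algebraically independent coordinates, the images of $f$ under the embeddings $k \to \C$ that send $s$ to $\xi$ are all convergent, and that one of them is meromorphic on $\C$. Then $f$ is rational.
\end{prop}

\begin{proof}
By Kronecker's criterion, it is enough to show that $H_n := \det(f_{i+j})_{0 \leq i,j \leq n}$ vanishes for large $n$. Since $f$ is bounded, the norm
\[
Q_n := \mathrm N_{k/\Q(s)}\bigl(a^{(n+1)^2}H_n\bigr)
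\]
is a polynomial with integer coefficients, of degree $O(n^2)$. For a convergent series, $|H_n|^{1/n^2}$ is bounded, and for a series which is meromorphic on $\C$, it tends to $0$ (see \cite{Pol}). Taking the product over the embeddings, we see that $|Q_n(\xi)|^{1/n^2} \to 0$ almost everywhere on the cube. This finishes the proof when $d=0$.

In general, by Egorov's theorem, the convergence is uniform on a set $E$ of positive measure. The Remez inequality in several variables \cite{BG} provides a constant $C_E$ such that the coefficients of any real polynomial $Q$ are at most $C_E^{1+\deg Q}\sup_E|Q|$ in absolute value. The coefficients of $Q_n$ thus tend uniformly to $0$, and $Q_n=0$ for large $n$.
\end{proof}

\section{Algebraicity}

We still assume that $\sigma$ is of type (Q), and we let $y$ be a $(\delta,\sigma)$-algebraic series with hull $F$. An automorphism $\varphi$ of the field $\C$ acts on $\cP$ through the coefficients. It commutes with $\delta$, and $\varphi\sigma\varphi^{-1}$ is of type (Q) with multiplier $\varphi(q)$. For this new automorphism, $\varphi(F)$ is the hull of $\varphi(y)$. Since the definition of the uniform part is purely algebraic, we have $\varphi(F_0) = \varphi(F)_0$. Proposition \ref{conv} and theorem \ref{contin} therefore show that
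\begin{equation} \label{conj}
\varphi(F) \text{ consists of convergent series, and } \varphi(F_0) \subset \cM \text{ if } |\varphi(q)| \neq 1.
\end{equation}
Note also that a power series that belongs to $\cM$ is meromorphic on $\C$.

\begin{thm}[Algebraicity] \label{transc}
If $q$ is transcendental, then any $(\delta,\sigma)$-algebraic series is algebraic over $\C(x)$.
\end{thm}

\begin{proof}
By theorem \ref{ramif}, it is enough to show that any $c \in F_0$ is algebraic over $\C(x)$. After a change of variable, $f := x^bc$ is a power series for some integer $b$. It lies in $F$, and proposition \ref{bounded} shows that it is bounded over some $\Z[s]$ with $s_1=q$. An embedding $k \to \C$ that sends $s$ into $[2,3]^d$ extends to an automorphism $\varphi$ of $\C$ with $|\varphi(q)| \geq 2$. By \eqref{conj}, the series $\varphi(f)$ is meromorphic on $\C$. Proposition \ref{borel} shows that $f$ is rational.
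\end{proof}

\begin{thm} \label{integer}
If $|q| \neq 1$, then any $(\delta,\sigma)$-algebraic series $y \in \Z[[x]]$ is algebraic over $\C(x)$.
\end{thm}

\begin{proof}
We may assume that $q$ is algebraic. Let $\mathcal E \subset \cP$ be the set of series $x^{-b}f(x^{1/m})$ with $b \in \Z$ and $f$ bounded over $\Z$. This is a field, it contains $y$, and it is stable under $\delta$ and $\sigma$. It is also algebraically closed, by Eisenstein's argument. Indeed, a series which is algebraic over $\mathcal E$ has algebraic coefficients. After a change of variable $x \mapsto ax^m$ and clearing denominators, it becomes a power series which is a simple root of a polynomial over $\cO[[x]]$, where $\cO$ is a ring of algebraic integers of finite rank. The computation of lemma \ref{rec} with $r=0$ gives $\alpha z = x\Phi(x,z)$ with $\alpha \in \cO\setminus\{0\}$ and $\Phi \in \cO[[x]][z]$, for a larger $\cO$. It follows that $\alpha^nz_n \in \cO$ for all $n$.

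Let $c$ be a coefficient of the minimal polynomial of $y$ over $F_0$. Any automorphism of $\C$ over $\overline\Q$ fixes $y$ and preserves $F_0$. It thus fixes $c$, and $c$ has algebraic coefficients. Now $c$ is algebraic over $\C(x,\sigma^i\delta^jy : i,j \geq 0)$, and the Puiseux series over $\overline\Q$ are linearly disjoint from $\C$ over $\overline\Q$. Hence $c$ is algebraic over $\overline\Q(x,\sigma^i\delta^jy : i,j \geq 0)$, and $c \in \mathcal E$. By \eqref{conj} and proposition \ref{borel} with $d=0$, it is a rational function of some $x^{1/m}$.
\end{proof}

\begin{xmps}
\begin{enumerate}
\item If $q$ is algebraic, there is a non trivial relation $\sum a_iq^i=0$ with $a_i \in \Z$, and $y = \exp(x)$ satisfies
\[
\prod_i y(q^ix)^{a_i}=1.
\]
Thus theorem \ref{transc} holds for no algebraic $q$, and one cannot replace $\Z$ with $\Q$ in theorem \ref{integer}.
\item The series $\sum_n x^{n^2}$, the Eisenstein series and the generating series of partitions have integer coefficients, and they are transcendental and differentially algebraic. By theorem \ref{integer}, if $y$ is one of them and $|q| \neq 1$, then all the $y(q^ix)$ for $i \in \Z$ are algebraically independent over $\C(x)$.
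\end{enumerate}
\end{xmps}

\end{document}
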